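\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Existence of non-radial solutions of degree one for the
Ginzburg-Landau system in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the Ginzburg-Landau system for maps from $\R^n$ to $\R^n$, we
construct, for every $n\geq3$, a continuum of non-radial entire solutions
of degree one whose modulus tends to one at infinity. This answers a
question of Brezis negatively in all of these dimensions. We also show that
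the modulus converges at an algebraic rate, which is the optimal rate
$|x|^{-2}$ when $n\geq4$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Superconductors, superfluids and liquid crystals are described by an order
parameter whose modulus is nearly constant, except near defects, where it
is forced to vanish for topological reasons. In Ginzburg-Landau theory, the
core of a point defect is modeled by a solution $u:\R^n\to\R^n$ of
\begin{equation}
\label{eq:GL}
  -\Delta u=u(1-|u|^2)\qquad\text{in }\R^n
\end{equation}
which satisfies
\begin{equation}
\label{eq:infty}
  |u(x)|\to1\qquad\text{as }|x|\to\infty\,.
\end{equation}
The unit of length here is the coherence length, and the associated energy is
\[
  E(u,\Omega)=\int_\Omega e_u\,dx\,,\qquad
  e_u=\frac12|\nabla u|^2+\frac14(1-|u|^2)^2\,.
\]
The charge of the defect, $\deg(u,\infty)$, is the degree of $u/|u|$ on
large spheres. The standard defect of degree one is
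\[
  U(x)=\rho_0(|x|)\frac{x}{|x|}\,,
\]
where $\rho_0$ increases strictly from $0$ to $1$ and
$1-\rho_0(R)=\OO(R^{-2})$ (cf.\ \cite{fagu00,gu97}). We call a solution
\emph{radial} if it coincides with $U$ up to a translation of the domain and
an orthogonal transformation of the target.

Brezis \cite[Open Problem 3]{br99} asked whether, for $n\geq3$, every
solution of \eqref{eq:GL} which satisfies \eqref{eq:infty}, possibly with a
good rate of convergence, and has degree $\pm1$, must be radial.

In the plane the answer is positive, and no rate is needed. This follows from
a theorem of Mironescu \cite{mi96} and the recent proof that
\eqref{eq:infty} implies finite potential energy \cite{cwyy26,lyyyz26}. The
non-radial planar solutions of \cite{clwy26} have higher degree. For $n=3$,
Millot \& Pisante \cite{mipi10} proved that a solution of \eqref{eq:GL} is
radial if it has degree $\pm1$ and $1-|u|=\OO(|x|^{-2})$, and also if
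\begin{equation}
\label{eq:MP}
  E(u,B_R)=4\pi R+o(R)\qquad\text{as }R\to\infty\,.
\end{equation}
Ignat \& Nguyen \cite{igng26} have recently shown, in every dimension, that
the minimizer in a ball with boundary values $x/|x|$ is radially symmetric.
In the negative direction, counterexamples were found for $n=8$ by Farina
\cite{fa04} and for $n=6$ by Ge \& Xie \cite{gexi10}. They are obtained by
separation of variables from special polynomial maps of $\Sp^7$ and $\Sp^5$.
To our knowledge, the question has remained open for $n=3$ in the absence of
the quadratic rate, and for all $n\geq4$ other than $6$ and $8$.

We show that the answer is negative in every dimension $n\geq3$.

\begin{theorem}
\label{thm:main}
Let $n\geq3$ and $L>0$. There exists a smooth solution $u$ of
\eqref{eq:GL}--\eqref{eq:infty}, with $\deg(u,\infty)=1$, which vanishes both
at the origin and at a point of $\partial B_L$. In particular, $u$ is not
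radial. Moreover,
\begin{enumerate}
\item If $n\geq4$, then
\[
  0\leq1-|u(x)|^2\leq C|x|^{-2}\qquad\text{and}\qquad E(u,B_R)\leq CR^{n-2}\,.
\]
\item If $n=3$, then for some $\beta>0$
\[
  0\leq1-|u(x)|^2\leq C|x|^{-\beta}\qquad\text{and}\qquad
  E(u,B_R)=12\pi R+o(R)\,.
\]
\end{enumerate}
As $L$ varies, one obtains a continuum of solutions which are distinct modulo
isometries of the domain and of the target.
\end{theorem}

\begin{remark}
\normalfont Together with the results quoted above, Theorem \ref{thm:main}
gives the following picture for $n\geq2$. Under \eqref{eq:infty} alone, all
solutions of degree one are radial if and only if $n=2$. Under the condition
$1-|u|=\OO(|x|^{-2})$, they are all radial if and only if $n\leq3$. A faster
rate is incompatible with a non-zero degree, by \eqref{eq:smy} below. We do
not determine the best exponent $\beta$ for $n=3$; by \cite{mipi10} one cannot
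take $\beta=2$.
\end{remark}

The solutions are produced by a parity argument for the fixed point index,
and the main task is to prove \eqref{eq:infty}. For this we borrow the
idea that Almog, Berlyand, Golovaty \& Shafrir \cite{abgs15} used for
superconductors carrying an electric current. In the polar form
$u=\rho e^{i\chi}$, the equation for the modulus is coercive. Hence the modulus
is slaved to the phase, $1-\rho^2\approx\epsilon^2|\nabla\chi|^2$, with
estimates that are uniform in the ratio $\epsilon$ of the coherence length to
the macroscopic scale. We use this principle as a source of a priori
estimates, valid at all scales at once (Lemmas \ref{lem:offaxis} and
\ref{lem:slave}). They reduce the problem to one for the direction $u/|u|$.

For $n\geq4$ a blow-down argument then suffices. For $n=3$ energy concentrates
along the axis of symmetry, in a thin tube whose cross-section is close to a
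harmonic sphere. The modulus could drop wherever this tube pinches, and we have
to show that it does not pinch far from the origin. We do so by proving that
its radius is, to leading order, a convex function. A pinch would then force
the tube to open almost linearly, which contradicts an algebraic rate of
convergence of $u$ to $x/|x|$ away from the axis.

Several other ingredients have precedents. The instability of the equator
map and a reflection symmetry underlie the harmonic self-maps of spheres in
\cite{bich97,cowa01}. Degree theory is applied, in a different way, in
\cite{clwy26}. Concentration along lines is studied in \cite{hlp92,liwa02},
and virial identities are used to control the scale of a bubble for wave maps
in \cite{jela18}.

We construct the solutions in Section \ref{sec:exist}. In Section
\ref{sec:modulus} we estimate their modulus and settle the case $n\geq4$. The
three-dimensional case occupies Sections \ref{sec:far} and \ref{sec:axis},
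and the proof of Theorem \ref{thm:main} is completed at the end of the latter.

\section{Solutions with prescribed zeros}
\label{sec:exist}

Throughout, $C$ and $c$ denote positive constants that may depend on $n$ and on
the solution, but not on the points or radii under consideration. We set
\[
  V=1-|u|^2\,,\qquad \Theta(x_0,R)=R^{2-n}E(u,B(x_0,R))\,,\qquad
  \Theta(R)=\Theta(0,R)\,.
\]
For a solution of \eqref{eq:GL}, the tensor
$e_u\delta_{ik}-\partial_iu\cdot\partial_ku$ is divergence free. This gives the
Pohozaev identity
\begin{equation}
\label{eq:poh}
  (n-2)E(u,B_R)+\frac12\int_{B_R}V^2
  =R\int_{\partial B_R}\big(e_u-|\partial_\nu u|^2\big)
\end{equation}
and the monotonicity formula
\begin{equation}
\label{eq:mono}
  \Theta'(R)=R^{2-n}\int_{\partial B_R}|\partial_\nu u|^2
  +\frac12R^{1-n}\int_{B_R}V^2\,,
\end{equation}
both of which hold about any center.

Let $p=2$ if $n=3$ and $p=3$ if $n\geq4$, and let $q=n-p$. We write
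$x=(y,z)\in\R^p\times\R^q$ and $r=|y|$. Maps which commute with
$O(p)\times O(q)$ have the form
\begin{equation}
\label{eq:ansatz}
  u(x)=\Big(f(r,|z|)\frac{y}{|y|}\,,\;g(r,|z|)\frac{z}{|z|}\Big)\,.
\end{equation}
We denote by $u^*$ the map obtained by changing $g$ into $-g$. The solution
$U$ corresponds to $f_0=\rho_0\,r/|x|$ and $g_0=\rho_0\,|z|/|x|$. A continuous
map of the form \eqref{eq:ansatz} will be called \emph{admissible} if
\begin{equation}
\label{eq:adm}
  f_0\leq f\leq1\qquad\text{and}\qquad |g|\leq g_0\,.
\end{equation}
For $n\geq4$ we let $\Theta_*=\int_{B_1}r^{-2}dx$, which is the Dirichlet
energy in $B_1$ of the equator map $(y/|y|,0)$.

We begin with the boundary data.

\begin{lemma}
\label{lem:path}
There is a constant $\bar\Theta$, with $\bar\Theta=12\pi$ if $n=3$ and
$\bar\Theta<\Theta_*$ if $n\geq4$, for which the following holds. For every
large $R$ there is a path $\{h_a\}_{0\leq a\leq1}$ of smooth admissible maps on
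$\partial B_R$, continuous in the uniform norm, such that $|h_a|\leq1$,
$h_1=h_0^*$, and
\[
  \sup_a\frac{R^{3-n}}{n-2}\int_{\partial B_R}
  \Big(\frac12|\nabla_{\rm tan}h_a|^2+\frac14(1-|h_a|^2)^2\Big)
  \leq\bar\Theta+o(1)\qquad\text{as }R\to\infty\,.
\]
\end{lemma}

\begin{proof}
Let first $n\geq4$. For $\psi=\psi(r)\in C_c^\infty(0,1/2)$, let $\omega_\psi$
be the map on $\Sp^{n-1}$ with $(f,g)=(\cos\psi,\sin\psi)$. Then
\[
  \frac12\int_{\Sp^{n-1}}|\nabla\omega_\psi|^2=(n-2)\Theta_*
  +\frac12\int_{\Sp^{n-1}}\Big[|\nabla\psi|^2
  -\Big(\frac2{r^2}-\frac{q-1}{|z|^2}\Big)\sin^2\psi\Big]\,.
\]
Since the Hardy constant of $\R^3$ is $1/4<2$, some
$\psi_0\in C_c^\infty(0,\infty)$ satisfies
$\int(r^2\psi_0'^2-2\psi_0^2)\,dr<0$. The quadratic part of the last integral
above is therefore negative at $\psi_0(r/b)$ for all small $b>0$. Choose two
such functions $\psi_1,\psi_2$ with disjoint supports, and set
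\[
  \psi^a=\kappa(\psi_1\cos\pi a+\psi_2\sin\pi a)\,.
\]
For a small fixed $\kappa>0$ we have $|\psi^a|\leq1/2$, and the energies of the
maps $\omega_{\psi^a}$ do not exceed $(n-2)\bar\Theta$ for some
$\bar\Theta<\Theta_*$. Let $\chi$ be smooth, with $\chi(r)=r$ near $0$ and
$\min(r/2,1)\leq\chi\leq1$, and put $h_a(x)=\chi(r)\omega_{\psi^a}(x/R)$. The
cut-off adds $\OO(R^{n-4})$ to the energy. For large $R$ we have
$f\geq1/2\geq f_0$ and $|g|\leq1/2\leq g_0$ wherever $\psi^a\neq0$. Elsewhere
$f=\chi\geq r/R$ and $g=0$. Hence $h_a$ is admissible.

Let now $n=3$. On the upper hemisphere we write the polar angle as
$Q(s)=2\arctan e^s$ with $s\leq0$. The Dirichlet energy of the map
\eqref{eq:ansatz} on the whole sphere is then
\begin{equation}
\label{eq:sphere}
  2\pi\int_{-\infty}^0(f_s^2+g_s^2+f^2)\,ds\,.
\end{equation}
For $b\geq0$ take $(f,g)=\rho_0(R)(\sin\varphi_b,\cos\varphi_b)$, where
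\[
  \varphi_b(s)=\max\{Q(s),\pi-Q(s+b)\}\,.
\]
These maps are admissible because $Q\leq\varphi_b\leq\pi-Q$, and $b=0$ gives
$U^*$. As $|\varphi_b'|=\sin\varphi_b$, the energy \eqref{eq:sphere} is at most
$4\pi$ times the total variation of $\cos\varphi_b$, hence at most $12\pi$. We
increase $b$ until the map agrees with $U$ outside two polar caps of area
$1/R$, and then join it to $U$ by a segment. By convexity, admissibility and
the bound $12\pi$ persist on this segment. The potential energy is $\OO(1/R)$
along the whole path.

Finally, we smooth the path by applying $e^{2\tau}e^{\tau\Delta}$, where
$\Delta$ is the Laplacian of the unit sphere. This operator fixes $U$. It
preserves the inequalities $f\geq f_0$ and $|g|\leq g_0$, since each of them
says that certain odd functions are non-negative on a hemisphere. For
$\tau=\tau(R)$ small enough, the modulus is at most $e^{2\tau}\rho_0(R)\leq1$
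and the energy increases by at most $1/R$.
\end{proof}

\begin{proposition}
\label{prop:exist}
For every $n\geq3$ and $L>0$ there exists an admissible solution $u$ of
\eqref{eq:GL} such that $|u|\leq1$, $g(0,L)=0$, and
\begin{equation}
\label{eq:bound}
  \Theta(x_0,R)\leq\bar\Theta\qquad\text{for all }x_0\in\R^n,\ R>0\,.
\end{equation}
\end{proposition}

\begin{proof}
Fix a large $R>L$, and let $\K\subset C(\bar B_R,\R^n)$ be the closed, bounded,
convex set of admissible maps. For $u\in\K$ let $v=\A_au$ be the solution of
\[
  -\Delta v+4v=(5-|u|^2)u\quad\text{in }B_R\,,\qquad
  v=h_a\quad\text{on }\partial B_R\,.
\]
The map $(a,u)\mapsto\A_au$ is continuous and compact, and $v$ has the form
\eqref{eq:ansatz}.

{\em Step 1:} Show that $\A_a\K\subset\K$. On $[0,1]^2$ the function
$G(f,g)=f(5-f^2-g^2)$ is increasing in $f$ and non-increasing in $g$. Hence
\eqref{eq:adm} implies
\[
  G(f_0,g_0)\leq G(f,g)\leq4\qquad\text{and}\qquad |G(g,f)|\leq G(g_0,f_0)\,.
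\]
The component $v_1$ vanishes on $\{y_1=0\}$, so the maximum principle in the
half ball $\{y_1>0\}$ gives $U_1\leq v_1\leq1$ there. In the same way,
$|v_{p+1}|\leq U_{p+1}$ in the half ball $\{z_1>0\}$. Thus $v$ is admissible.

{\em Step 2:} Show that some $\A_a$ has a fixed point with $g(0,L)=0$. Suppose
that this is false. Then the fixed point indices $i_\pm(a)$ of $\A_a$ on the
relatively open sets $\{u\in\K:\pm g(0,L)>0\}$ are defined (cf.\
\cite{grdu03}). By homotopy invariance they do not depend on $a$. By
additivity and the convexity of $\K$, we have $i_++i_-=1$. On the other hand,
the homeomorphism $u\mapsto u^*$ exchanges the two sets and conjugates $\A_0$ to
$\A_1$. Hence $i_+=i_-$, which is impossible for integers with sum one.

{\em Step 3:} Let $R\to\infty$. The fixed point of Step 2 solves \eqref{eq:GL}
in $B_R$ and is smooth up to the boundary. It satisfies $|u|\leq1$ by the
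maximum principle. By \eqref{eq:poh}, \eqref{eq:mono} and Lemma
\ref{lem:path}, we have $\Theta(R')\leq\bar\Theta+o(1)$ for all $R'\leq R$. By
elliptic estimates, a subsequence converges in $C^2_{\rm loc}$ to an admissible
entire solution with $g(0,L)=0$ and $\Theta\leq\bar\Theta$. Since
$\Theta(x_0,\cdot)$ is non-decreasing and its limit at infinity does not depend
on $x_0$, \eqref{eq:bound} follows.
\end{proof}

From now on, $u$ denotes a solution given by Proposition \ref{prop:exist}.

\section{Estimates for the modulus}
\label{sec:modulus}

The modulus obeys the equation
\begin{equation}
\label{eq:amp}
  -\Delta V+2(1-V)V=2|\nabla u|^2\,.
\end{equation}
We shall combine it with two known results. The first, due to Smyrnelis
\cite[Theorem 3.5]{sm15}, states that entire solutions of \eqref{eq:GL} satisfy
$|\nabla u|^2\leq V$. Then $|\Delta V|\leq2V$ by \eqref{eq:amp}, and with
Harnack's inequality and interior estimates we obtain
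\begin{equation}
\label{eq:smy}
  |\nabla u|^2\leq V\,,\qquad e_u\leq V\,,\qquad |\nabla V|\leq CV\,.
\end{equation}
The second is the small energy estimate \cite{chst89,liwa02}: there is
$\epsilon_0(n)>0$ such that $\Theta(x_0,R)\leq\epsilon_0$ implies
$e_u\leq CR^{-2}$ in $B(x_0,R/2)$. If $R$ is large, it follows that
$V\leq1/2$ and $-\Delta V+V\leq CR^{-2}$ in this ball. Comparison with an
exponential barrier then yields
\begin{equation}
\label{eq:epsreg}
  \Theta(x_0,R)\leq\epsilon_0\quad\Longrightarrow\quad
  V\leq CR^{-2}\ \text{ in }B(x_0,R/4)\,.
\end{equation}
For bounded $R$ this implication is trivial.

\begin{lemma}
\label{lem:offaxis}
We have $V\leq C(1+r)^{-2}$ in $\R^n$.
\end{lemma}

\begin{proof}
Let $x_0=(y_0,z_0)$ with $r_0=|y_0|\geq1$. In view of \eqref{eq:epsreg}, it is
enough to show that $\Theta(x_0,\tau^2r_0)\leq C/|\log\tau|$ for $0<\tau<1/8$.

Suppose first that $|z_0|\geq r_0/4$. The function $f$ is a positive solution of
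$-\Delta f+(p-1)r^{-2}f=Vf$ in $\{r>0\}$. Testing with $\xi^2/f$, we get
\[
  \int V\xi^2\leq\int\Big(|\nabla\xi|^2+\frac{p-1}{r^2}\xi^2\Big)
\]
for every Lipschitz $\xi$ with compact support in $\{r>0\}$. Take for $\xi$ the
logarithmic cut-off in the plane of the variables $(r,|z|)$ which equals one
on the disc of radius $\tau^2r_0$ about $(r_0,|z_0|)$ and vanishes outside the
concentric disc of radius $\tau r_0$. The weight $r^{p-1}|z|^{q-1}$ is
comparable to a constant there. Hence the planar integral of $V$ over the
smaller disc is at most $C/|\log\tau|$. Each orbit of $O(p)\times O(q)$ meets
$B(x_0,\tau^2r_0)$ in a set of measure at most $C(\tau^2r_0)^{n-2}$, and
$e_u\leq V$. The required bound follows.

If $|z_0|<r_0/4$, we may assume that $y_0=(r_0,0,\dots)$. In $B(x_0,r_0/2)$ we
have $u_1\geq U_1\geq c$, and hence $-\Delta u_1=Vu_1\geq c\,e_u$. Green's
representation and monotonicity give
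\begin{align*}
  1\geq u_1(x_0)\geq c\int_{B(x_0,r_0/4)}\frac{e_u\,dx}{|x-x_0|^{n-2}}
  &\geq c\int_0^{r_0/4}\Theta(x_0,R)\frac{dR}R\\
  &\geq c\,|\log\tau|\,\Theta(x_0,\tau^2r_0)\,.\qedhere
\end{align*}
\end{proof}

\begin{remark}
\label{rem:limit}
\normalfont Let $x_j\in\{y=0\}$, $R_j\to\infty$, and $u_j(x)=u(x_j+R_jx)$. By
Lemma \ref{lem:offaxis} and \eqref{eq:smy},
\[
  |\nabla u_j|^2+|\Delta u_j|+R_j^2(1-|u_j|^2)\leq Cr^{-2}\,.
\]
Thus a subsequence converges in $C^1_{\rm loc}(\{r>0\})$ to a map $v$ with
$|v|=1$. The rescaled energy densities $R_j^2e_u(x_j+R_jx)$ are bounded by
$Cr^{-2}$ and converge to $\frac12|\nabla v|^2$ in $\{r>0\}$. The identity
$\Div(u_j\wedge\nabla u_j)=0$ passes to the limit. Therefore $v$ is a harmonic
map into $\Sp^{n-1}$, real analytic in $\{r>0\}$.
\end{remark}

\begin{proposition}
\label{prop:high}
If $n\geq4$, then $V\leq C|x|^{-2}$.
\end{proposition}

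\begin{proof}
Suppose that $|x_j|^2V(x_j)\to\infty$. Then $R_j=|x_j|\to\infty$, and by Lemma
\ref{lem:offaxis} we may assume that $x_j/R_j\to\bar x=(0,\bar z)$. Let $v$ be a
limit of $u(R_j\,\cdot)$. Since $p=3$, the function $r^{-2}$ is locally
integrable. By dominated convergence, the energy densities and the stress
tensors converge in $L^1_{\rm loc}(\R^n)$. Hence $v$ is a stationary harmonic
map, and by \eqref{eq:bound} its density at $\bar x$ is at most $\bar\Theta$.
This density is positive, for otherwise \eqref{eq:epsreg} would bound
$R_j^2V(x_j)$.

By \eqref{eq:mono}, $v$ is homogeneous of degree zero. Thus it has the form
\eqref{eq:ansatz} with $(f,g)=(\cos\psi,\sin\psi)$, where
$\psi=\psi(r/|z|)\in[-\pi/2,\pi/2]$ and $|t\psi'(t)|\leq C$. The maps
$v(\bar x+\tau x)$ obey the same bounds on their gradients and Laplacians as
$v$. Along a sequence $\tau\to0$ they therefore converge strongly in
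$H^1_{\rm loc}$ to a harmonic map
\[
  \omega=\Big(\cos\psi_\infty(r)\frac y{|y|}\,,\;\sin\psi_\infty(r)\,\bar z\Big)\,,
  \qquad 0<\frac12\int_{B_1}|\nabla\omega|^2\leq\bar\Theta\,.
\]
As a tangent map of a stationary harmonic map, $\omega$ is homogeneous, so
$\psi_\infty$ is constant. Since $\Delta\omega$ is parallel to $\omega$, we have
$\sin\psi_\infty\cos\psi_\infty=0$. As $\omega$ is not constant, it equals
$(y/|y|,0)$. Its energy in $B_1$ is then $\Theta_*>\bar\Theta$, a contradiction.
\end{proof}

In the remainder of the paper, except for the final proof of Theorem
\ref{thm:main}, we take $n=3$. We extend $f$ evenly and $g$ oddly in $z$, so
that $u=(fe^{i\theta},g)$ in cylindrical coordinates. The next lemma bounds
$V$ by the angular part $f^2/r^2$ of $|\nabla u|^2$, uniformly up to the axis.

\begin{lemma}
\label{lem:slave}
For $n=3$ we have
\begin{equation}
\label{eq:slave}
  r|\nabla f|\leq Cf\qquad\text{and}\qquad r^2e_u\leq r^2V\leq Cf^2\,.
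\end{equation}
\end{lemma}

\begin{proof}
Let $F=f/r$, which is bounded since $|\nabla u|\leq1$. Regarded as a function on
$\R^4\times\R$, radial in the first variable, $F$ is a positive solution of
$\Delta F+VF=0$; the axis is removable because it has zero capacity. By Lemma
\ref{lem:offaxis}, Harnack's inequality and interior estimates apply uniformly
on balls of radius $(1+r)/2$. They give $|\nabla F|\leq CF/(1+r)$. This proves
the first inequality. Integrating along a path that first moves a distance
$|x-x'|$ away from the axis, we also get
\begin{equation}
\label{eq:temper}
  F(x')\leq C(1+|x-x'|)^CF(x)\,.
\end{equation}

We claim that
\begin{equation}
\label{eq:claim}
  -\Delta V+V=2|\nabla u|^2+2V^2-V\leq CF^2\,.
\end{equation}
Where $f\geq1/2$, this follows from \eqref{eq:smy} and Lemma
\ref{lem:offaxis}. Where $f\leq1/2$ and $V\leq c_0\leq1/4$, we have $g^2\geq1/2$.
The identity
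\begin{equation}
\label{eq:gradg}
  g\nabla g=-f\nabla f-\tfrac12\nabla V
\end{equation}
then gives $|\nabla u|^2\leq C(F^2+V^2)$, and \eqref{eq:claim} holds once $c_0$
is fixed small enough.

It remains to show that $F\geq c$ on $\{V\geq c_0\}$. On this set $r$ is
bounded. If $F$ tended to zero along a sequence in it, then by
\eqref{eq:temper} some vertical translates of $u$ would converge to a solution
$(0,0,g_\infty)$ with $g_\infty^2\not\equiv1$. Its energy in $B_R$ would be at most
$12\pi R$. However, for a bounded entire scalar solution in $\R^3$, the energy
in $B_R$ divided by $R^2$ is non-decreasing \cite{mo89}. This contradiction
proves \eqref{eq:claim}.

Since $V$ is bounded, \eqref{eq:claim} shows that $V$ is at most the convolution
of $CF^2$ with $e^{-|x|}/(4\pi|x|)$. By \eqref{eq:temper}, $V\leq CF^2$.
\end{proof}

\section{The far field in dimension three}
\label{sec:far}

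In this section we show that the concentration of energy is confined to a
region which is thinner, by a power of $|x|$, than any cone about the axis.

\begin{proposition}
\label{prop:far}
Let $n=3$. Then $\Theta(R)\to12\pi$ as $R\to\infty$, and there exists
$\alpha\in(0,1/2)$ such that
\begin{equation}
\label{eq:far}
  f\leq C\frac r{|x|}\qquad\text{whenever }r\geq|x|^{1-\alpha}
  \text{ and }|x|\text{ is large.}
\end{equation}
Furthermore, if $Z_j\to\infty$ and $R_j/Z_j\to0$, then
\begin{equation}
\label{eq:8pi}
  \limsup_{j\to\infty}\Theta\big((0,Z_j),R_j\big)\leq8\pi\,.
\end{equation}
\end{proposition}

\begin{proof}
In the half space $z\geq0$ we use the variable $s\leq0$ of \eqref{eq:sphere} and
$t=\log|x|$. Put
\[
  \sigma=\frac r{|x|}=\frac1{\cosh s}\in[e^s,2e^s]\,,\qquad w=(f,g)\,.
\]
Then \eqref{eq:GL} becomes
\begin{equation}
\label{eq:w}
  w_{ss}+\sigma^2(w_{tt}+w_t)-(f,0)+r^2Vw=0\,.
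\end{equation}
By \eqref{eq:adm} and \eqref{eq:slave}, for $t\geq0$,
\begin{equation}
\label{eq:wbounds}
  f\geq c\sigma\qquad\text{and}\qquad |w_s|\leq Cf\,.
\end{equation}
The function $D(t)=12\pi-\Theta(e^t)$ is non-negative and non-increasing. For
large $T$ we set
\[
  J=[T-1,T+1]\,,\qquad \delta=D(T-2)-D(T+3)+e^{-T}\,,
\]
so that $\delta\to0$ as $T\to\infty$. Our goal is the inequality
$D(T+3)\leq C\delta$. All constants below are independent of $T$, and $o(1)$
refers to $T\to\infty$. Fix a function $\zeta_1\in C_c^\infty(-1,1)$ with
$\int\zeta_1^2=1$, let $\zeta(t)=\zeta_1(t-T)^2$, and write
$\av{\,\cdot\,}$ for the average with respect to $\zeta\,dt$.

{\em Step 1:} Estimate the derivatives in $t$. Let
\[
  d(t)=\int_{-\infty}^0\big(\sigma^2|w_t|^2+r^2V^2\big)\,ds
  =\frac1{4\pi}\int_{\partial B_{e^t}}\big(|\partial_\nu u|^2+V^2\big)\,.
\]
Integrating \eqref{eq:mono}, we find
\begin{equation}
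\label{eq:diss}
  e^{-T}\int_{B_{e^{T+2}}}V^2+\int_{T-2}^{T+2}d(t)\,dt\leq C\delta\,.
\end{equation}
The field $\dot u=x\cdot\nabla u$ satisfies
\[
  -\Delta\dot u+2(u\cdot\dot u)u=V\dot u+2Vu\,.
\]
We test this equation with $\xi^2\dot u$, where $\xi$ is $r$ times a cut-off in
$t$ which equals one on $J$ and is supported in $(T-2,T+2)$. The coercive term
$2\xi^2(u\cdot\dot u)^2$ absorbs $2\xi^2V\,u\cdot\dot u$ at the cost of
$\xi^2V^2/2$. Since $|\nabla\xi|^2+\xi^2V\leq C$, we obtain
\[
  \int\xi^2|\nabla\dot u|^2\leq C\int_{\{|t-T|<2\}}\big(|\dot u|^2+r^2V^2\big)\,dx
  \leq Ce^{3T}\delta\,.
\]
As $dx=e^{3t}\sigma^2\,ds\,dt\,d\theta$, this and \eqref{eq:diss} give
\begin{equation}
\label{eq:second}
  \int_J\int_{-\infty}^0\sigma^2\big(|w_t|^2+|w_{st}|^2+\sigma^2|w_{tt}|^2\big)
  \,ds\,dt\leq C\delta\,.
\end{equation}
Set $m(s)=\|\sigma w_{st}(s,\cdot)\|_{L^2(J)}$. By \eqref{eq:second} and the
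Sobolev inequality in $s$,
\begin{equation}
\label{eq:trace}
  \int_{-\infty}^0m^2\,ds+\sup_{s\leq0}\|\sigma w_t(s,\cdot)\|_{L^2(J)}^2
  \leq C\delta\,.
\end{equation}

Next, consider
\[
  H=|w_s|^2-f^2-\sigma^2|w_t|^2-\tfrac12r^2V^2\,,
\]
which tends to zero as $s\to-\infty$. By \eqref{eq:w},
\[
  H_s=-\frac{\sigma'}{\sigma}\big(2\sigma^2|w_t|^2+r^2V^2\big)
  -2\sigma^2(\partial_t+1)(w_s\cdot w_t)\,.
\]
We average in $t$, integrate by parts, and use $|\sigma'|\leq\sigma$,
$|\zeta'|\leq C\sqrt\zeta$, \eqref{eq:wbounds} and \eqref{eq:diss}. This yields
\begin{equation}
\label{eq:H}
  |\av H(s)|\leq C\delta
  +C\sqrt\delta\,\Big(\int_{-\infty}^s\sigma^2\av{f^2}\Big)^{1/2}
  \leq C\delta+C\sqrt\delta\,\sigma\,.
\end{equation}

{\em Step 2:} Describe $u$ in the region $e^s\geq\delta^{1/4}$, $t\in J$.
Wherever $u\neq0$ and $r>0$, we write
\[
  w=\rho(\sin\varphi,\cos\varphi)\,,\quad 0<\varphi<\pi\,,\qquad
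  \mu=\log\tan\frac\varphi2\,.
\]
Then $\mu_s=\varphi_s/\sin\varphi$ and
$|w_s|^2-f^2=f^2(\mu_s^2-1)+\rho_s^2$. Since $\delta\geq e^{-T}$, we have
$r\geq c\delta^{-3/4}$ in the present region. Lemma \ref{lem:offaxis} and
\eqref{eq:smy} give
\begin{equation}
\label{eq:small}
  V+r^2V^2+\rho_s^2\leq C\delta^{3/2}\,.
\end{equation}
By \eqref{eq:trace}, \eqref{eq:H} and \eqref{eq:small}, we have
$|\av{|w_s|^2-f^2}|\leq C\sqrt\delta\,\sigma$.

For fixed $s$, the oscillation of $w$ over $J$ is at most
$C\sqrt\delta/\sigma\leq C\sigma$, and that of $w_s$ is at most $Cm/\sigma$. By
\eqref{eq:wbounds}, the values of $f(s,\cdot)$ on $J$ are thus comparable, and
the oscillation of $|w_s|^2-f^2$ is at most $Cf(\sqrt\delta+m)/\sigma$.
Consequently, for every $t\in J$,
\begin{equation}
\label{eq:mu}
  |\mu_s^2-1|\leq C\frac{\sqrt\delta+m}{\sigma^2}\,,\qquad
  \int_s^0|\mu_s^2-1|\leq C\sqrt\delta\,e^{-2s}\,.
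\end{equation}

We have $|\Delta u|\leq Cr^{-2}$ and $|\Delta f|\leq Cfr^{-2}$. Interior
estimates on balls of radius $r/2$ therefore show that
$\mu_s=(gf_s/f-g_s)/\rho$ is bounded in $C^{1/2}$ as a function of $s$. By
\eqref{eq:mu} we can then fix a large constant $A$ such that
\[
  |\mu_s^2-1|\leq\tfrac12\quad\text{on }[s_0,0]\times J\,,\qquad
  \text{where }e^{s_0}=A\delta^{1/4}\,.
\]
Passing from $u$ to $u^*$ changes neither $f$ nor the energy density, so we may
assume that $\mu_s>0$ on this rectangle. As $g$ is odd in $z$, we have
$\mu(0,t)=0$. Hence, on $[s_0,0]\times J$,
\begin{equation}
\label{eq:outer}
  |\mu-s|\leq C\sqrt\delta\,e^{-2s}\leq C\,,\qquad f\leq C\sigma\,,\qquad
  0<\varphi\leq\frac\pi2\,.
\end{equation}
Moreover, for $s\geq s_0$,
\begin{equation}
\label{eq:outeren}
  \int_s^0(\varphi_s^2+\sin^2\varphi)
  =2\cos\varphi(s,t)+\int_s^0(\mu_s-1)^2\sin^2\varphi
  =2\cos\varphi(s,t)+o(1)\,,
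\end{equation}
since the last integral is at most $C\sqrt\delta\,|s_0|$ by \eqref{eq:mu}.

Fix $\tau\in(0,1)$. By \eqref{eq:outer} and \eqref{eq:outeren}, the part
$\{\sigma\geq\tau\}$ of a large upper hemisphere carries energy at least
$2\pi(1-\tau^2)-o(1)$. It follows that $\Theta_\infty:=\lim\Theta\geq4\pi$.
Equality would make $u$ radial, by the result of \cite{mipi10} stated at
\eqref{eq:MP}. Since $u$ has more than one zero,
\begin{equation}
\label{eq:gap}
  4\pi<\Theta_\infty\leq12\pi\,.
\end{equation}
The upper half of the shell $\{\,||x|-Z|<\tau Z\}$ has energy
$\Theta_\infty\tau Z+o(Z)$, and the ball $B((0,Z),\tau Z)$ lies in its part
$\{\sigma<\tau\}$. Hence $\Theta((0,Z),\tau Z)\leq8\pi+4\pi\tau^2+o(1)$ as
$Z\to\infty$. By monotonicity, \eqref{eq:8pi} follows.

{\em Step 3:} Extend the bound $f\leq C\sigma$, in the mean, down to
$\sigma\approx\sqrt\delta$. By \eqref{eq:trace} there is $s_1\in[s_0,s_0+1]$ with
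$m(s_1)^2\leq C\delta$. Let $P(t)=(f+f_s)(s_1,t)$. We have
\[
  f_s=f(\mu_s\cos\varphi+\rho_s/\rho)\,,\qquad
  g_s=\rho_s\cos\varphi-f\mu_s\sin\varphi\,.
\]
Step 2 and \eqref{eq:trace} therefore give
\begin{equation}
\label{eq:P}
  c\delta^{1/4}\leq P\leq C\delta^{1/4}\,,\qquad
  \|P'\|_{L^2(J)}\leq C\delta^{1/4}\,,\qquad g_s(s_1,\cdot)^2\leq C\delta\,.
\end{equation}
Multiplying the first component of \eqref{eq:w} by $e^s$ and integrating, we get
\begin{equation}
\label{eq:lambda}
  e^s(f-f_s)=\lambda+\gamma_t+\gamma\,,
\end{equation}
where
\[
  \lambda=\int_{-\infty}^se^{s'}r^2Vf\,ds'\,,\qquad
  \gamma=\int_{-\infty}^se^{s'}\sigma^2f_t\,ds'\,.
\]
The function $\lambda$ is non-negative and non-decreasing in $s$, and
$\|\gamma(s,\cdot)\|_{L^2(J)}\leq C\sqrt\delta\,e^{2s}$ by \eqref{eq:diss}. Put
$\Lambda=\av\lambda(s_1)$. For $s\leq s_1$, \eqref{eq:lambda} yields
\[
  -\big(e^{-s}\av f\big)_s\leq\Lambda e^{-2s}+C\sqrt\delta\,.
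\]
Integrating up to $s_1$ and using \eqref{eq:outer}, we obtain
\begin{equation}
\label{eq:favg}
  \av f\leq C(e^s+\sqrt\delta)+\Lambda e^{-s}\qquad\text{for }s\leq s_1\,.
\end{equation}
Since $f\leq1$, it follows that $\av f^2\leq C(e^{2s}+\delta+\Lambda e^{-s})$.
We also have $\av{f^2}\leq\av f^2+C\int_Jf_t^2\,dt$. Hence
$\int_{-\infty}^{s_1}\sigma^2\av{f^2}\leq C(\delta+\Lambda)$, and by
\eqref{eq:H},
\[
  -\av H(s_1)\leq C\delta+C\sqrt{\delta\Lambda}\,.
\]
On the other hand, \eqref{eq:P}, \eqref{eq:lambda} and the positivity of
$\lambda$ show that, at $s=s_1$,
\begin{align*}
  -\av H&\geq\av{P(f-f_s)}-C\delta\\
  &=e^{-s_1}\av{P\lambda}
  +e^{-s_1}\int_J\gamma\,\big(\zeta P-(\zeta P)'\big)\,dt-C\delta
  \geq c\Lambda-C\delta\,.
\end{align*}
Therefore $\Lambda\leq C\delta$. Defining $s_2$ by $e^{s_2}=\sqrt\delta$, we
conclude from \eqref{eq:favg} that
\begin{equation}
\label{eq:neck}
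  \av f\leq Ce^s\qquad\text{for }s_2\leq s\leq s_1\,.
\end{equation}

{\em Step 4:} Bound the energy on a suitable sphere from below. By
\eqref{eq:diss}, \eqref{eq:second}, \eqref{eq:neck} and Chebyshev's inequality,
we can fix $t\in J$ for which
\begin{equation}
\label{eq:good}
  f(s_2,t)^2+d(t)+\int_{-\infty}^0\sigma^4|w_{tt}+w_t|^2\,ds\leq C\delta\,,
  \qquad\int_{s_2}^{s_1}f\,ds\leq C\delta^{1/4}\,.
\end{equation}
Since $|\nabla V|\leq CV$, we have $V^2\leq Cd(t)\leq C\delta$ on the sphere
$|x|=e^t$. Thus $\varphi$ is defined for all $s\leq0$, and $|\cos\varphi|\to1$ as
$s\to-\infty$. As $f_s$ is bounded, \eqref{eq:good} also shows that $f=o(1)$
uniformly on $[s_2,s_1]$. Therefore $g>0$ on $[s_2,0)$, and
$\cos\varphi(s_2)\geq1-C\delta$.

By \eqref{eq:smy}, we have $V(\varphi_s^2+\sin^2\varphi)+\rho_s^2\leq Cr^2V^2$ on
this sphere. Hence \eqref{eq:poh}, \eqref{eq:sphere}, \eqref{eq:diss} and
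\eqref{eq:good} give
\begin{equation}
\label{eq:I}
  \Theta(e^t)=2\pi I+\OO(\delta)\,,\qquad
  I=\int_{-\infty}^0(\varphi_s^2+\sin^2\varphi)\,ds\,.
\end{equation}

We claim that, for large $T$, the function $g(\cdot,t)$ vanishes at some $s<s_2$.
Otherwise $0<\varphi\leq\pi/2$ on $(-\infty,0]$ along a sequence $T\to\infty$. By
\eqref{eq:w} and \eqref{eq:good},
\begin{equation}
\label{eq:pend}
  (\rho^2\varphi_s)_s=\rho^2\sin\varphi\cos\varphi+o(1)\qquad
  \text{in }L^2(-\infty,0)\,.
\end{equation}
Recall that $\varphi_s$ and $I$ are bounded and that $s_0\to-\infty$. Any limit of
translates of $\varphi$ centered in $(-\infty,s_0]$ thus solves
$\varphi''=\sin\varphi\cos\varphi$ on $\R$, takes values in $[0,\pi/2]$, and has
$\int\sin^2\varphi<\infty$. Being convex and bounded, it is constant, and hence
zero. So $\varphi\to0$ uniformly on $(-\infty,s_0]$. Testing \eqref{eq:pend} with
$\varphi$, which is bounded in $L^2$, we find that this interval contributes
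$o(1)$ to $I$. By \eqref{eq:outeren}, $I\leq2+o(1)$. This contradicts
\eqref{eq:gap} and \eqref{eq:I}, and the claim follows.

As $s$ increases from $-\infty$ to $0$, the function $\cos\varphi$ therefore
passes successively through the values $\pm1$, $0$, $\cos\varphi(s_2)$ and $0$.
Hence
\[
  I\geq2\int_{-\infty}^0|(\cos\varphi)_s|\,ds\geq6-C\delta\,,
\]
and \eqref{eq:I} gives $D(T+3)\leq D(t)\leq C\delta$. By the definition of
$\delta$, this means that
\[
  D(T+3)\leq\frac C{C+1}\big(D(T-2)+e^{-T}\big)
\]
for all large $T$. Consequently $D(T)$, and with it $\delta$, decays exponentially
in $T$. In particular $\Theta_\infty=12\pi$, and \eqref{eq:far} follows from
\eqref{eq:outer}.
\end{proof}

\section{Estimates near the axis}
\label{sec:axis}

Given a point $x_0$ on the axis, we define
\[
  S(R)=\sup_{B(x_0,R)}rf\,,\qquad
  N(R)=\int_{B(x_0,R)}\Big(|u_z|^2+\frac12V^2\Big)\,.
\]
Note that $0<S(R)\leq R$. For a harmonic sphere of radius $b$ we have
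$rf=2br^2/(b^2+r^2)$, so $S$ measures the width of the tube. The constants in
this section do not depend on $x_0$.

Testing the stress tensor with the vector field $\chi(r)\zeta(z)\,(y,0)$, where
$\chi$ and $\zeta$ are smooth cut-offs, we obtain the virial identity
\begin{equation}
\label{eq:virial}
  \int\chi\zeta\Big(|u_z|^2+\frac12V^2\Big)
  =\int\chi\zeta'\,ru_r\cdot u_z-\int r\chi'\zeta\,\big(e_u-|u_r|^2\big)\,.
\end{equation}
Let $\epsilon=S(R)/R$, and measure $z$ from $x_0$. Take $\chi$ and $\zeta$ equal
to one for $r,|z|\leq R/2$ and vanishing for $r,|z|\geq2R/3$, with
$|\chi'|\leq C/R$ and $\zeta'^2\leq C\zeta/R^2$. In $B(x_0,R)$ we have
$f\leq\min(1,\epsilon R/r)$. By \eqref{eq:slave} and the Cauchy-Schwarz
inequality,
\begin{equation}
\label{eq:cacc}
  \int_{\{r,|z|\leq R/2\}}\Big(|u_z|^2+\frac12V^2\Big)
  \leq\frac C{R^2}\int_{B(x_0,R)}f^2\leq CR\,\epsilon^2\log\frac2\epsilon\,.
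\end{equation}
The right-hand side is at most $CR\epsilon^{3/2}$, and hence
\begin{equation}
\label{eq:SN}
  S(R)\geq c\,N(R/2)^{2/3}R^{1/3}\,.
\end{equation}

The following lemma expresses the convexity of a thin tube.

\begin{lemma}
\label{lem:convex}
For every $\tau\in(0,1/4)$ there exists $\epsilon_1>0$ such that
$1\leq S(R)\leq\epsilon_1R$ implies
\begin{equation}
\label{eq:three}
  S(\tau R)\leq S(\tau^2R)+4\tau S(R)\,.
\end{equation}
\end{lemma}

\begin{proof}
Consider any sequence of centers and radii with $S(R)\geq1$ and
$\epsilon=S(R)/R\to0$. It suffices to prove \eqref{eq:three} along a
subsequence. We rescale $B(x_0,R)$ to $B_1$, keep the notation $(r,z)$ for the new
variables, and set
\[
  \psi=\frac{rf}\epsilon\,,\qquad M=\log\frac1\epsilon\,,\qquad
  r_-=M\epsilon\,,\qquad r_+=M^{-5}\,.
\]
Let $\LL=\partial_r^2-r^{-1}\partial_r+\partial_z^2$, so that
$\LL\psi=-R^2V\psi$. By \eqref{eq:slave}, we have in $B_1$
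\begin{equation}
\label{eq:psi}
  0\leq\psi\leq1\,,\qquad|\nabla\psi|\leq\frac Cr\,,\qquad
  0\leq-\LL\psi\leq C\frac{\epsilon^2}{r^4}\,.
\end{equation}
By \eqref{eq:cacc},
\begin{equation}
\label{eq:psiz}
  2\pi\epsilon^2\int_0^{1/2}\!\!\int_{-1/2}^{1/2}\psi_z^2\,dz\,\frac{dr}r
  \leq\int_{\{r,|z|\leq1/2\}}|u_z|^2\leq C\epsilon^2M\,.
\end{equation}

{\em Step 1:} Show that $\psi$ is nearly independent of $r$ between $r_-$ and
$r_+$. Let $r\leq1/4$. By \eqref{eq:psiz} there is $r'\in[r,r+r/M]$ with
$\int\psi_z^2(r',z)\,dz\leq CM^2$. With the gradient bound in \eqref{eq:psi}, this
gives $|\psi(r,z)-\psi(r,z')|\leq C/M$ for $|z|\leq2/5$ and $|z-z'|\leq M^{-4}$.
Let $\bar\psi$ be the mollification of $\psi$ in $z$ at the scale $M^{-4}$. For
$|z|\leq2/5$ we then have $|\bar\psi-\psi|\leq C/M$ and
$|\bar\psi_{zz}|\leq CM^8$. Thus, by \eqref{eq:psi},
\[
  -CM^8-C\epsilon^2r^{-4}\leq r\,(\bar\psi_r/r)_r\leq CM^8\,.
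\]
Integrating from $r$ to $1/4$, we get
\[
  -CM^8r|\log r|\leq\bar\psi_r\leq CM^8r|\log r|+C\epsilon^2r^{-3}\,.
\]
A second integration shows that, uniformly for $|z|\leq2/5$,
\begin{equation}
\label{eq:flat}
\begin{aligned}
  \psi(r,z)&\leq\psi(r_+,z)+o(1)&&\text{if }0<r\leq r_+\,,\\
  \psi(r,z)&=\psi(r_+,z)+o(1)&&\text{if }r_-/2\leq r\leq2r_+\,.
\end{aligned}
\end{equation}

Let $\hat\psi(z)$ be the mean of $\psi(\cdot,z)$ over $[r_-,r_+]$ with respect to
$dr/r$. Since $\log(r_+/r_-)=M(1+o(1))$, \eqref{eq:psiz} shows that $\hat\psi$ is
bounded in $H^1(-1/2,1/2)$. Along a subsequence it converges, weakly and
uniformly, to a function $\ell$ with $0\leq\ell\leq1$. We may then replace
$\psi(r_+,z)$ by $\ell(z)$ in \eqref{eq:flat}. As $r^2|\LL\psi|\leq CM^{-2}$ for
$r\geq r_-/2$, interior estimates give $r|\nabla\psi|\to0$ uniformly on
\[
  \Sigma=\{r_-\leq r\leq r_+\,,\ |z|\leq1/3\}\,.
\]

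{\em Step 2:} Show that $\ell$ is convex on $[-1/3,1/3]$. On $\Sigma$ we have
$f\leq\epsilon/r\leq1/M$ and $Rr\geq MS(R)\geq M$. By \eqref{eq:smy} and
\eqref{eq:slave}, it follows that $V+r|V_r|\leq CRrV\leq Cf^2$. Hence $|g|\to1$ on
$\Sigma$, and \eqref{eq:gradg} gives $r|g_r|\leq Cf^2$. Since
$rf_r=(\epsilon/r)(r\psi_r-\psi)$, we obtain, uniformly on $\Sigma$,
\begin{equation}
\label{eq:ur}
  rf_r=-\frac\epsilon r\big(\ell(z)+o(1)\big)\,,\qquad
  rg_r=o\Big(\frac\epsilon r\Big)\,.
\end{equation}

We now use the rescaled form of \eqref{eq:virial}, with
$0\leq\zeta\in C_c^\infty(-1/3,1/3)$ and with a cut-off $\chi$ which equals one for
$r\leq1/4$ and vanishes for $r\geq1/2$. The last integral there is
$\OO(\epsilon^2)$. On the part of the support of $\chi\zeta$ outside $\Sigma$,
\[
  \int r^2|u_r|^2\leq C\int\min(1,\epsilon/r)^2\leq C\epsilon^2\log M\,.
\]
The error terms in \eqref{eq:ur} have norm $o(\epsilon\sqrt M)$ in $L^2(\Sigma)$.
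By \eqref{eq:psiz}, both of these contribute $o(\epsilon^2M)$ to
$\int\chi\zeta'\,ru_r\cdot u_z$. On the left-hand side of \eqref{eq:virial} we
retain only $\int_\Sigma\zeta f_z^2$. Dividing by $2\pi\epsilon^2M$, we find
\[
  \frac1M\int_{r_-}^{r_+}\!\!\int\big(\zeta\psi_z^2+\zeta'\ell\,\psi_z\big)\,dz\,
  \frac{dr}r\leq o(1)\,.
\]
By Jensen's inequality,
$\int(\zeta\hat\psi'^2+\zeta'\ell\,\hat\psi')\,dz\leq o(1)$. Weak lower
semicontinuity then gives
\[
  \int\ell'\,(\zeta\ell)'\,dz\leq0\,.
\]
By density this holds for all non-negative $\zeta\in H^1_0(-1/3,1/3)$. Hence
$\ell''\geq0$ in the open set $\{\ell>0\}$. A continuous non-negative function with
this property is convex.

{\em Step 3:} Prove \eqref{eq:three}. Since $\ell$ is convex and $0\leq\ell\leq1$,
we have $\ell(z)\leq\ell(0)+3|z|$ for $|z|\leq1/3$. By \eqref{eq:flat}, the
inequality
\begin{equation}
\label{eq:barrier}
  \psi\leq\ell(0)+3|x|+o(1)
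\end{equation}
holds in $B_{1/3}\cap\{r\leq r_+\}$. It also holds on $\partial B_{1/3}$, because
$\psi\leq1$. We have $\LL|x|=0$ and $\LL r^{-2}=8r^{-4}$. By \eqref{eq:psi}, the
function $\psi+C\epsilon^2r^{-2}-3|x|$ is therefore a subsolution of $\LL$ in
$B_{1/3}\cap\{r>r_+\}$. As $\epsilon/r_+\to0$, the maximum principle gives
\eqref{eq:barrier} in the whole of $B_{1/3}$. Finally,
\[
  \ell(0)=\psi(r_+,0)+o(1)\leq\frac{S(\tau^2R)}{S(R)}+o(1)\,.
\]
Taking the supremum of \eqref{eq:barrier} over $B_\tau$, we obtain
\eqref{eq:three}.
\end{proof}

Lemma \ref{lem:convex} does not apply at the scales where $S(R)$ is comparable to
$R$. There we use \eqref{eq:8pi}, which leaves no room for one tube inside
another.

\begin{lemma}
\label{lem:thick}
Let $x_j=(0,Z_j)$ and $a_j\geq1$ satisfy $\Theta(x_j,a_j)\geq\epsilon_0$, and let
$S$ and $N$ be centered at $x_j$. Suppose that $R_j/a_j\to\infty$,
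$Z_j/R_j\to\infty$, and $S(R_j)\geq\epsilon_1R_j$ for some $\epsilon_1>0$. Then
$\liminf N(R_j)/R_j>0$.
\end{lemma}

\begin{proof}
Suppose that $N(R_j)/R_j\to0$ along a subsequence. Let $v$ be a limit of
$u(x_j+R_j\,\cdot)$ as in Remark \ref{rem:limit}. We may assume that the rescaled
energy measures converge weakly to a measure
$\mathfrak m\geq\frac12|\nabla v|^2dx$. By monotonicity and \eqref{eq:8pi},
\begin{equation}
\label{eq:measure}
  \mathfrak m(\bar B_K)\geq\epsilon_0K\,,\qquad \mathfrak m(B_K)\leq8\pi K
  \qquad\text{for all }K>0\,.
\end{equation}
We have $v_z=0$ in $B_1\cap\{r>0\}$, and hence in $\{r>0\}$ by analyticity. Thus
$v=(e^{i\theta}\sin\varphi,\cos\varphi)$, where $\varphi$ solves
$\varphi''=\sin\varphi\cos\varphi$ in the variable $\log r$. By
\eqref{eq:measure}, $v$ has finite energy per unit length, so
$\varphi'^2=\sin^2\varphi$. The assumption on $S(R_j)$ provides a point of
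$\bar B_1$ at which $r\geq\epsilon_1$ and $\sin\varphi\geq\epsilon_1$. Consequently,
for some $b>0$,
\[
  \frac12|\nabla v|^2=\frac{4b^2}{(b^2+r^2)^2}\,.
\]
This function has integral $4\pi$ over the plane. By dominated convergence,
\[
  8\pi K-\frac12\int_{B_K}|\nabla v|^2
  \leq\int_{\R^2}|\nabla v|^2\min\Big(\frac{r^2}K,K\Big)\,dy\to0
  \qquad\text{as }K\to\infty\,.
\]
The upper bound in \eqref{eq:measure} now forces the non-negative measure
$\mathfrak m-\frac12|\nabla v|^2dx$ to vanish. But then
$\mathfrak m(\bar B_K)=\OO(K^3)$ as $K\to0$, contrary to the lower bound.
\end{proof}

\begin{proposition}
\label{prop:three}
If $n=3$, there exists $\beta>0$ such that $V\leq C|x|^{-\beta}$.
\end{proposition}

\begin{proof}
Let $K\geq1$ be such that $r|\nabla f|\leq Kf$, and let $\alpha$ be given by
Proposition \ref{prop:far}. Set $\eta=\alpha/(8K)$ and $\beta=\eta/20$. Fix
$\tau\leq2^{-6}$ with $8\tau^\eta\leq1$, and let $\epsilon_1$ be the corresponding
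constant in Lemma \ref{lem:convex}.

Suppose that $V(x')\geq|x'|^{-\beta}$ along a sequence of points $x'=(y,Z)$ tending
to infinity; we omit the index. By symmetry we may assume that $Z\geq0$. Lemma
\ref{lem:offaxis} gives $|y|\leq C|x'|^{\beta/2}$, so that $Z/|x'|\to1$. Put
$x_0=(0,Z)$ and $a=Z^{2\beta}$. For large $Z$ we have $x'\in B(x_0,a/4)$ and
$V(x')\geq\frac12a^{-1/2}$. By \eqref{eq:epsreg} and \eqref{eq:smy},
\begin{equation}
\label{eq:start}
  \Theta(x_0,a)\geq\epsilon_0\qquad\text{and}\qquad N(a)\geq c/a\,.
\end{equation}
We estimate $S$ at the scale $\bar R=Z^{1-\alpha/2}$ in two ways.

{\em Step 1:} Obtain an upper bound. By \eqref{eq:far}, we have
$f\leq CZ^{-\alpha/2}$ for $r=\bar R$ and $|z-Z|\leq\bar R$. Integrating
$r|f_r|\leq Kf$, we get $f\leq CZ^{-\alpha/2}(\bar R/r)^K$ in $B(x_0,\bar R)$. Since
$f\leq f^{1/K}$,
\begin{equation}
\label{eq:upper}
  S(\bar R)\leq C\bar R\,Z^{-4\eta}\,.
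\end{equation}

{\em Step 2:} Obtain a lower bound. Let $R_0$ be the largest of the numbers
$\tau^i\bar R$, $i=0,1,\dots$, for which either $S(R_0)>\epsilon_1R_0$ or
$R_0\leq a^3$. By \eqref{eq:upper}, we have $\tau a^3<R_0<\bar R$ for large $Z$.
Along a subsequence,
\[
  N(R_0)\geq cR_0a^{-4}\,.
\]
Indeed, this follows from Lemma \ref{lem:thick} in the first case, and from
\eqref{eq:start} in the second. Write $R_k=\tau^{-k}R_0$, $S_k=S(R_k)$, and
$\bar R=R_{k_1}$. By \eqref{eq:SN} and the choice of $R_0$,
\begin{equation}
\label{eq:Sk}
  \epsilon_1R_k\geq S_k\geq cR_0\,a^{-8/3}\tau^{-k/3}\geq1
  \qquad\text{for }1\leq k\leq k_1\,,
\end{equation}
provided that $Z$ is large. Lemma \ref{lem:convex} therefore gives
$S_k\leq S_{k-1}+4\tau S_{k+1}$ for $1\leq k<k_1$. For these $k$,
\begin{equation}
\label{eq:double}
  S_k\geq2S_{k-1}\quad\Longrightarrow\quad
  S_{k+1}\geq\frac{S_k}{8\tau}\geq\tau^{-(1-\eta)}S_k\geq2S_k\,.
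\end{equation}
Let $k_0$ be the first $k\in\{1,\dots,k_1\}$ with $S_k\geq2S_{k-1}$, and let
$k_0=k_1$ if there is none. Then
\[
  S_{k_0-1}\leq2^{k_0-1}S_0\leq\tau^{-(k_0-1)/6}R_0\,.
\]
Comparing with \eqref{eq:Sk}, we find $\tau^{-k_0}\leq Ca^{16}$; this is trivial
if $k_0=1$. Iterating \eqref{eq:double} from $k_0$ and using \eqref{eq:Sk} once
more, we obtain
\[
  S(\bar R)\geq\tau^{-(k_1-k_0)(1-\eta)}S_{k_0}
  \geq c\Big(\frac{\bar R}{R_0}\Big)^{1-\eta}R_0\,a^{-19}
  \geq c\bar R\,Z^{-3\eta}\,.
\]
For large $Z$ this contradicts \eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $n\geq3$, and let $u$ be the solution of Proposition \ref{prop:exist}. The
estimates in the theorem, and hence \eqref{eq:infty}, follow from
\eqref{eq:bound} and Propositions \ref{prop:high}, \ref{prop:far} and
\ref{prop:three}. By its symmetry $u$ vanishes at the origin, and since
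$g(0,L)=0$ it also vanishes on $\{y=0,\ |z|=L\}$.

By \eqref{eq:infty}, $g(0,|z|)$ has a constant sign for large $|z|$. Replacing $u$
by $u^*$ if necessary, we may take it to be positive. Since $f>0$ for $y\neq0$,
the homotopy $(1-\tau)u(x)+\tau x$, $0\leq\tau\leq1$, does not vanish on large
spheres. Hence $\deg(u,\infty)=1$.

Finally, $u$ is real analytic, so its zero set consists of the origin and of
finitely many spheres $\{y=0,\ |z|=L_i\}$. The set of their radii contains $L$,
and it is determined by the zero set up to isometry. Each class of solutions
modulo isometries therefore accounts for only finitely many values of $L$, and
there is a continuum of classes.
\end{proof}

\end{document}
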